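\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[Undecidability of the existence of sections]{Undecidability of the existence problem\\ for sections over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a surface bundle over a surface has a section. The base may be any given closed orientable surface of genus at least two, and the genus of the fiber may be fixed. We also prove that no algorithm decides whether a Lefschetz fibration over the 2-sphere has a section, even when the genus and the number of singular fibers are fixed. The proofs encode the word problem in the choice of a simple closed curve in the base.
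\end{abstract}
\maketitle

\section{Introduction}\label{int}

Let $p:E\to W$ be a fibration with connected fiber over a closed connected oriented surface. The existence problem asks whether $p$ has a \emph{section}, that is, a continuous map $s:W\to E$ with $ps=\id_W$. When $W$ has positive genus and the fundamental group $\Phi$ of the fiber is finite, Turaev \cite{Tu} solved this problem completely: a section exists if and only if an explicit sum over irreducible representations of $\Phi$ is non-zero. He asked for a version of his theorems for infinite $\Phi$. The most studied infinite case is that of surface groups, which arises for surface bundles and for Lefschetz fibrations. We show that in both settings there is no effective criterion of any kind.

These fibrations are described by finite data. Let $S$ be a closed oriented surface of genus $g\geq 2$, and fix a finite set of generators of its mapping class group $\Mod(S)$. An oriented $S$-bundle over a surface of genus $h\geq 1$ is given by its monodromy, a list of $2h$ words in the generators satisfying the surface relation. A Lefschetz fibration over $S^2$ with fiber $S$ and $n$ critical points is given by a list of $n$ right Dehn twists with product $1$. Our main results are the following two theorems.

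\begin{theor}\label{t1}
There is a constant $C$ with the following property. For any $h\geq 2$ and any odd $g\geq Ch$, no algorithm decides whether a given oriented bundle with closed base of genus $h$ and closed fiber of genus $g$ has a section.
\end{theor}

\begin{theor}\label{t2}
For every sufficiently large $g$, there is an integer $n$ such that no algorithm decides whether a given Lefschetz fibration over $S^2$ of genus $g$ with $n$ critical points has a section. This holds both for continuous and for smooth sections.
\end{theor}

In each case we start with an arbitrary finitely presented group. From a word $w$ in its generators we compute a fibration that has a smooth section if $w=1$ and has no continuous section if $w\neq 1$.

A bundle as in Theorem \ref{t1} has a section if and only if the extension
\begin{equation}\label{ext}
1\to\Phi\to\pi_1(E)\to\pi_1(W)\to 1
\end{equation}
splits, see \cite{Hi}. Thus the splitting problem for extensions of surface groups by surface groups is undecidable, although all three groups in \eqref{ext} have solvable word problem. Our bundles are flat, and they all acquire a section over one fixed double covering of $W$. The proof also applies to free groups $\Phi$, see Section \ref{free}.

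One might try to treat an infinite $\Phi$ by applying Turaev's criterion to all its finite quotients. The next statement shows that this local-to-global principle fails.

\begin{corol}\label{c1}
For $h$ and $g$ as in Theorem \ref{t1}, there is a bundle without sections such that $\pi_1(E)/\Phi'\to\pi_1(W)$ splits for every finite index subgroup $\Phi'\subset\Phi$ that is normal in $\pi_1(E)$. In particular, the profinite completion of \eqref{ext} splits.
\end{corol}

Surface bundles over surfaces with fiber of genus $\geq 2$ and without sections were constructed by Endo (see \cite{Hi}) and by Li, Litt, Salter, and Srinivasan \cite{LLSS}. Their obstructions come from nilpotent quotients of $\Phi$. For bundles with finite monodromy group, the existence problem is a system of equations with rational constraints in a Fuchsian group, and so it is decidable by \cite{DG}. Whether every Lefschetz fibration over $S^2$ has a section was open for a long time. Baykur and Hamada \cite{BH} recently found counterexamples of genus $7$ and $9$, using an obstruction recalled in Lemma \ref{sec}(b). Hillman and Pedrotti \cite{HP} gave a necessary and sufficient condition in the form of an equation in $\Phi$ twisted by the monodromy. By Theorem \ref{t2}, this condition cannot be made algorithmic.

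The source of undecidability in this paper is Mihailova's subgroup of a product of two free groups \cite{Mi}. It was used for extensions of free groups by Miller \cite{Mil} and for Hurwitz equivalence in braid groups by Liberman and Teicher \cite{LT}. Undecidability of the existence of simple loops in normal subgroups of surface groups is discussed in \cite{Ir}. The difficulty in our setting is that a section involves only a bounded number of unknowns, which must carry an arbitrarily long derivation of the equality $w=1$. We store this derivation in a simple closed curve in the base.

The proofs run as follows. For Theorem \ref{t1}, the fiber is a long cyclic chain of copies of one subsurface, and part of the monodromy is a half-turn of the chain. (A rotation of such a chain is used in \cite{LLSS} to obtain a homological obstruction.) Every section must travel along the chain. An Euler characteristic count shows that it crosses some copy along annuli only. We arrange that suitable annuli exist exactly when $w=1$. For Theorem \ref{t2}, we factor three commuting involutions into Dehn twists and obtain a fibration whose obstruction is a prescribed central element. We then add a fixed number of singular fibers. They leave the obstruction non-trivial when $w\neq 1$, and they produce a section after Hurwitz moves when $w=1$.

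We do not estimate the constants, and we do not treat bundles over the torus.

In what follows, surfaces are compact and oriented, and groups act on them on the left by orientation preserving diffeomorphisms. Mapping class groups fix the boundary pointwise. We write $[x,y]=xyx^{-1}y^{-1}$, and $\ncl{\cdot}$ stands for the normal closure.

\section{Groups and curves}

\subsection{The group $G$}
Fix a finitely presented group $G_0$ with unsolvable word problem \cite{No}, \cite{Bo}. Let $G$ be the free product of $G_0$ and the free group on $y_1,y_2$. For a word $w$ in the generators of $G_0$, set
$$v=v(w)=[[w,y_1],y_2].$$
If $w=1$ in $G_0$, then $v=1$ in $G$.

\begin{lemma}\label{central}
If $w\neq 1$ in $G_0$, then there is a homomorphism $j:G\to G'$ such that $j(v)$ is a central element of order two in $G'$.
\end{lemma}

\begin{proof}
The element $u=[w,y_1]$ has infinite order in $G_0*\langle y_1\rangle$. Multiply this group directly by a group $\langle\zeta\rangle$ of order two. The formulas $u\mapsto u\zeta$, $\zeta\mapsto\zeta$ define an automorphism of the subgroup $\langle u\rangle\times\langle\zeta\rangle$. Let $G'$ be the corresponding HNN extension with stable letter $y_2$. Then $\zeta$ is non-trivial and central in $G'$, and $[u,y_2]=\zeta$.
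\end{proof}

\subsection{Mihailova's subgroup}\label{mih}
Consider a finite presentation of a group, and let $F$ be the free group on its generators. The pairs $(f,f')\in F\times F$ such that $f$ and $f'$ have the same image in the group form a subgroup $M$. It is generated by the pairs $(x,x)$ and $(r,1)$, where $x$ runs over the generators and $r$ over the relators \cite{Mi}.

\subsection{Simple curves}\label{simple}
Let $c$ be a non-separating simple closed curve in a connected surface $\Sigma$. Cutting along $c$ gives a surface $\Sigma_c$ with two new boundary circles $c_-,c_+$. Take a base point on $c_-$ and an embedded arc $\ell\subset\Sigma_c$ leading from it to its twin on $c_+$. Set $P=\pi_1(\Sigma_c)\subset\pi_1(\Sigma)$ and $m=\ell c_+\ell^{-1}\in P$. Let $t\in\pi_1(\Sigma)$ be the inverse of the loop formed by $\ell$. Then $P$ and $t$ generate $\pi_1(\Sigma)$, and $tmt^{-1}$ is the loop $c_-$.

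\begin{lemma}\label{push}
Every $u\in P$ is congruent, modulo the normal closure of $m$ in $P$, to an element $u'\in P$ with the following property. For all $k\in\ZZ$, the conjugacy class of $tm^ku'$ is represented by a simple closed curve meeting $c$ once.
\end{lemma}

\begin{proof}
Cap $c_+$ with a disk. Dragging this disk around a loop gives a diffeomorphism of $\Sigma_c$ fixing the boundary. It carries $\ell$ to an embedded arc homotopic to $u'^{-1}\ell$, where the class of $u'$ in the fundamental group $P/\ncl{m}$ of the capped surface can be prescribed. This arc closes up to a simple curve representing $(tu')^{-1}$. Twisting along $c_+$ replaces $u'$ by $m^ku'$.
\end{proof}

\section{Reduction of Theorem \ref{t1} to a lemma}

In this section and the next, $W$ is a closed connected surface of genus $h\geq 2$ and $\pi=\pi_1(W)$. Its universal covering is denoted $\widetilde W$.

\subsection{Beads}
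A \emph{bead} is a connected surface $B$ with two boundary circles $\partial_0B,\partial_1B$, endowed with an action of $\pi$ that is trivial near $\partial B$. The boundary of a class $\xi\in H_1(B,\partial B;\ZZ)$ is an integer multiple of $[\partial_1B]-[\partial_0B]\in H_0(\partial B;\ZZ)$. We call this integer the \emph{degree} of $\xi$.

An element $\gamma\in\pi$ is \emph{passable} if it fixes a class of degree $1$. It is \emph{strongly passable} if it fixes pointwise a path from $\partial_0B$ to $\partial_1B$. Both properties are invariant under conjugation and inversion.

\begin{lemma}\label{bead}
There are a surface $B$, whose genus $d\geq 1$ does not depend on $h$, and classes $\kappa\in H_1(W;\ZZ/2)$, $\sigma\in H^1(W;\ZZ/2)$ with $\sigma(\kappa)=1$, such that each word $w$ determines a structure of a bead on $B$ with the following properties.

{\rm (a)} If $w=1$ in $G_0$, then $\kappa$ is represented by a simple closed curve whose conjugacy class in $\pi$ is strongly passable.

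{\rm (b)} If $w\neq 1$ in $G_0$, then $\sigma$ vanishes on all passable elements of $\pi$.

{\rm (c)} The generators of $\pi$ act by words, computable from $w$, in a fixed finite set of diffeomorphisms of $B$ that are the identity near $\partial B$.
\end{lemma}

This lemma is proved in Section \ref{pfbead}.

\subsection{Necklaces}\label{neck}
Let $B$ be a bead of genus $d$. Fix $\kappa\in H_1(W;\ZZ/2)$, with Poincar\'e dual $\kappa^*\in H^1(W;\ZZ/2)$, and an integer $e\geq 0$. Set $K=2h-1$. Let $B_1,\dots,B_K$ be copies of $B$, and let $B_0$ be a bead of genus $e$ with trivial action. Glue $\partial_1B_i$ to $\partial_0B_{i+1}$ for all $i$ modulo $K+1$. We obtain a closed surface $S'$ of genus $Kd+e+1$ with an action of $\pi$, and hence a bundle
$$p':E'=(\widetilde W\times S')/\pi\to W.$$
The $K+1$ gluing circles give disjoint two-sided hypersurfaces $W\times S^1\subset E'$, which we call \emph{walls}. They are $\pi_1$-injective and are all dual to the same class $\theta\in H^1(E';\ZZ/2)$. They cut $E'$ into the pieces $E'_i=(\widetilde W\times B_i)/\pi$.

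Let $E\to E'$ be the double covering with class $\theta+p'^*(\kappa^*)$. Then $E$ is a bundle over $W$. Its fiber $S$ is a cyclic chain of $2K+2$ beads and has genus
\begin{equation}\label{genus}
g=2(Kd+e)+1.
\end{equation}
The monodromy of $\gamma\in\pi$ is the action of $\gamma$ on all beads, composed with the half-turn of the chain if $\kappa^*(\gamma)=1$. By covering space theory, $E$ has a section if and only if $E'$ has a section $s$ with $s^*\theta=\kappa^*$.

\begin{lemma}\label{necklace}
{\rm (a)} If $\kappa$ is represented by a strongly passable simple closed curve, then $E$ has a section.

{\rm (b)} If $E$ has a section, then $\kappa$ is a sum of homology classes of passable elements of $\pi$.
\end{lemma}

\begin{proof}
(a) Let $c$ be the curve and let $\gamma\in\pi$ represent it. Each $B_i$ contains a path between its boundary circles that is fixed pointwise by $\gamma$. Joining these paths by arcs in the gluing circles, we get a loop $\ell:[0,1]\to S'$ which goes once around $S'$ and is fixed pointwise by $\gamma$. We base it at a point of $B_0$. This point is fixed by $\pi$, so it gives a constant section of $E'$.

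Over an annular neighborhood $c\times[0,1]$ of $c$, replace the constant section by the one given by the $\gamma$-equivariant map
$$\RR\times[0,1]\to S',\qquad (r,r')\mapsto\ell(r').$$
For the resulting section $s$, the class $s^*\theta$ is dual to $c$. Hence $s^*\theta=\kappa^*$.

(b) Take a section of $E'$ pulling $\theta$ back to $\kappa^*$. Among the maps $W\to E'$ homotopic to it and transverse to the walls, choose a map $s$ for which the preimage of the walls has the least number of circles. None of these circles bounds a disk in $W$. Otherwise an innermost one would be null-homotopic in its wall, and since $E'$ is aspherical, we could remove it by a homotopy of $s$.

Thus all components of the surfaces $W_i=s^{-1}(E'_i)$ have non-positive Euler characteristic. The sum of these characteristics is $2-2h$. Since $K>2h-2$, there is $i\in\{1,\dots,K\}$ such that all components of $W_i$ are annuli.

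The preimage of either wall of $E'_i$ represents $\kappa$. An annulus whose two boundary circles map to the same wall contributes zero modulo $2$. Therefore $\kappa$ is the sum of the cores of those annuli of $W_i$ which join the two walls.

Consider such an annulus. Since $p's$ is homotopic to the identity, the restriction of $s$ to it lifts to a map $\RR\times[0,1]\to\widetilde W\times B$ that is equivariant with respect to an element $\gamma\in\pi$ representing the core. Projecting to $B$, we get a map $\varphi$ with
$$\varphi(r+1,r')=\gamma\varphi(r,r'),\qquad \varphi(\RR\times\{0\})\subset\partial_0B,\qquad \varphi(\RR\times\{1\})\subset\partial_1B.$$
The path $\varphi(0,\cdot)$ then represents a class of degree $1$ fixed by $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Set $C=4d$, where $d$ is as in Lemma \ref{bead}. Every odd $g\geq Ch$ has the form \eqref{genus} with $e\geq 0$. Apply Section \ref{neck} to $\kappa$ and to the bead determined by $w$. This gives a bundle $E_w\to W$ with fiber of genus $g$. Its monodromy is computable from $w$ by Lemma \ref{bead}(c).

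If $w=1$, then $E_w$ has a section by Lemmas \ref{bead}(a) and \ref{necklace}(a), and this section can be smoothed. If $w\neq 1$, then a section would give $\sigma(\kappa)=0$ by Lemmas \ref{bead}(b) and \ref{necklace}(b), which is false. So an algorithm deciding the existence of sections would solve the word problem in $G_0$. \qed

\subsection{Proof of Corollary \ref{c1}}
Let $\Phi_k$ be the intersection of all subgroups of $\Phi$ of index at most $k$. Every finite index subgroup of $\Phi$ contains some $\Phi_k$. Whether $\pi_1(E_w)/\Phi_k\to\pi$ splits can be decided by inspecting the finitely many lifts of the generators of $\pi$.

Suppose that for every $w\neq 1$ one of these epimorphisms does not split. For $w=1$ they all split. Hence the set of words $w\neq 1$ is recursively enumerable. So is its complement, and the word problem in $G_0$ is solvable, a contradiction. This proves the first claim.

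For the bundle so obtained, the splittings for $k=1,2,\dots$ form an inverse system of finite non-empty sets. An element of its limit gives a homomorphism from $\pi$ to the profinite completion of $\pi_1(E_w)$. It extends to a splitting of the completed sequence. \qed

\subsection{Remark}\label{free}
Remove from $B_0$ a small open disk disjoint from the loop $\ell$ in the proof of Lemma \ref{necklace}(a). This gives a subbundle of $E_w$ whose fiber has free fundamental group of rank $2g+1$. It has a section if and only if $w=1$. Thus the existence problem is undecidable for free $\Phi$ as well.

\section{Proof of Lemma \ref{bead}}\label{pfbead}

In this section $F$ is the free group on the generators of $G$, and $M\subset F\times F$ is Mihailova's subgroup for $G$. We assume that $h=2$ until Section \ref{higher}.

\subsection{An action of $F\times F$}\label{strand}
The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free Fuchsian group uniformizing the thrice-punctured sphere. Its parabolic elements are non-zero in homology. Hence all non-trivial elements of its commutator subgroup are hyperbolic, and they fix no non-zero vector of $\RR^2$. Embed $F$ in this commutator subgroup.

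The resulting linear action of $F$ on $T=\RR^2/\ZZ^2$ fixes the points $0$ and $o=(1/2,0)$. Deform each free generator of $F$, relative to these points, so that it becomes the identity near two small disks centered at them. This gives an action of $F$ on the complement $T^0$ of the open disks.

Integration of the two coordinate 1-forms defines an $F$-equivariant homomorphism
$$H_1(T^0,\partial T^0;\ZZ)=H_1(T,\{0,o\};\ZZ)\to\RR^2.$$
It sends every class of odd degree into $o+\ZZ^2$, and hence to a non-zero vector. So such a class has trivial stabilizer in $F$.

Glue two copies of $T^0$ along one boundary circle. We obtain a surface $Z$ with two boundary circles, on which $F\times F$ acts with one factor on each copy. Restricting a class to the two copies, we see that
\begin{equation}\label{freeact}
\text{every class of odd degree in $H_1(Z,\partial Z;\ZZ)$ has trivial stabilizer in $F\times F$.}
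\end{equation}

\subsection{An action of $\pi$}
Apply Section \ref{simple} to a non-separating curve in $W$. The group $P$ is free on generators $a,b,m$, which we choose so that
$$\pi=\langle a,b,m,t\mid [a,b]\,m=tmt^{-1}\rangle.$$
Let $\kappa$ be the class of $t$. Let $\sigma$ be the exponent sum of $t$ modulo $2$.

Choose generators $\mu_i$ of $M$, indexed by $i\in\ZZ/k$ for some $k\geq 3$, so that $\mu_0=\mu_{-1}=1$. Let $\Omega$ be the set of $2k$ symbols $i^+,i^-$ with $i\in\ZZ/k$. We define an action of $\pi$ on $\Omega\times Z$ of the form
$$\gamma(\omega,x)=(\gamma\omega,\ \eta(\gamma,\omega)\,x),\qquad \eta(\gamma,\omega)\in F\times F.$$
The generators act as follows:
\begin{align*}
a(i^\pm,x)&=((i+1)^\pm,x), & b(i^\pm,x)&=(i^\pm,\mu_i^{\pm 1}x),\\
m(i^+,x)&=(i^+,x), & m(i^-,x)&=(i^-,\mu_i^{-1}\mu_{i-1}x),\\
t(i^+,x)&=(i^-,x)\ \text{ for } i\neq 0, & t(i^-,x)&=(i^+,\mu_ix)\ \text{ for } i\neq 0,\\
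t(0^\pm,x)&=(0^\pm,(1,v)x).
\end{align*}
Both $[a,b]m$ and $tmt^{-1}$ then act by
$$(i^+,x)\mapsto(i^+,\mu_{i-1}\mu_i^{-1}x),\qquad (i^-,x)\mapsto(i^-,x).$$
For $i=0$ this uses $\mu_0=\mu_{-1}=1$. So the defining relation of $\pi$ holds.

Let $J$ be a disk with $2k$ holes indexed by $\Omega$. Identify a collar of the holes with $\Omega\times S^1\times[0,1]$. Let $a$ and $t$ act on $J$ by diffeomorphisms which are the identity near the outer circle and which act on the collar through their actions on $\Omega$. Since $t$ fixes $0^+$, we may require that $t$ fix pointwise an arc from the outer circle to the hole $0^+$. Let $b$ and $m$ act trivially on $J$. This again respects the relation of $\pi$.

Let $\overline J$ be a mirror copy of $J$ with the same action. Glue one end of each \emph{strand} $\{\omega\}\times Z$ to the hole $\omega$ of $J$, and the other end to the hole $\omega$ of $\overline J$. The result is a bead
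$$B=J\cup(\Omega\times Z)\cup\overline J.$$
The surface $B$ does not depend on $w$. The action depends on $w$ only through the word $v$ in the formula for $t(0^\pm,x)$. This gives (c).

\subsection{The case $w=1$}
Here $(1,v)\in M$. The element $a^{-i}ba^i$ fixes $0^+$, and $\eta(a^{-i}ba^i,0^+)=\mu_i$. So there is a product $u$ of such elements and their inverses with $\eta(u,0^+)=(1,v)^{-1}$. The exponent sum of $a$ in $u$ is zero. Multiplying $u$ by $b$ if necessary, we may assume that the exponent sum of $b$ is even, because $\mu_0=1$.

By Lemma \ref{push}, there is $u'\in P$, congruent to $u$ modulo the normal closure of $m$ in $P$, such that $\gamma=tu'$ is represented by a simple closed curve. We may take the exponent sum of $m$ in $u'$ to be even. Then the curve represents $\kappa$.

The union of the strands $i^+$ is invariant under $P$, and $m$ acts trivially on it. So $u'$ acts on this union as $u$ does, and $\gamma$ fixes the strand $0^+$ pointwise. On $J$ and $\overline J$, the element $u'$ acts trivially. Hence $\gamma$ acts there as $t$, and it fixes the arcs leading to the holes $0^+$. Thus $\gamma$ is strongly passable, which proves (a).

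\subsection{The case $w\neq 1$}
Let $j:G\to G'$ be as in Lemma \ref{central}. The pairs $(f,f')\in F\times F$ such that $j(f)^{-1}j(f')$ is a power of $j(v)$ form a subgroup. The exponent of this power is a homomorphism $\chi$ from the subgroup to $\ZZ/2$. We have $\chi(M)=0$ and $\chi(1,v)=1$. In particular, $\chi$ is defined on all values of $\eta$.

Define $\epsilon:\Omega\to\ZZ/2$ by $\epsilon(i^+)=0$ and $\epsilon(i^-)=1$. For all $\gamma\in\pi$ and $\omega\in\Omega$,
\begin{equation}\label{parity}
\sigma(\gamma)=\chi(\eta(\gamma,\omega))+\epsilon(\gamma\omega)-\epsilon(\omega).
\end{equation}
Indeed, this is clear for the four generators, and it passes to products and inverses because $\eta(\gamma\gamma',\omega)=\eta(\gamma,\gamma'\omega)\,\eta(\gamma',\omega)$.

Suppose that $\gamma$ fixes a class $\xi\in H_1(B,\partial B;\ZZ)$ of degree $1$. By excision, $\xi$ restricts to a class $\xi_\omega\in H_1(Z,\partial Z;\ZZ)$ on each strand. The degrees of these classes add up to $1$, since the union of the boundary circles of the holes of $J$ is homologous to $\partial_0B$. Also, $\xi_{\gamma\omega}=\eta(\gamma,\omega)\xi_\omega$, so the degree is constant on the orbits of $\gamma$ in $\Omega$.

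Therefore some orbit has odd length $l$ and odd degree. For $\omega$ in this orbit, $\gamma^l\omega=\omega$ and $\eta(\gamma^l,\omega)$ fixes $\xi_\omega$. By \eqref{freeact}, $\eta(\gamma^l,\omega)=1$. Formula \eqref{parity} gives $\sigma(\gamma)=\sigma(\gamma^l)=0$. This proves (b).

\subsection{Higher genus}\label{higher}
For $h>2$, write $W$ as a connected sum of the genus two surface $W_2$ and another surface. Let $\pi$ act on $B$ through the pinching homomorphism $\pi\to\pi_1(W_2)$. Pull back $\sigma$, and let $\kappa$ again be the class of $t$. Claims (b) and (c) persist. So does (a), because the simple curve in $W_2$ can be isotoped off the disk used for the connected sum. \qed

\section{Reduction of Theorem \ref{t2} to a lemma}

\subsection{Positive words}
Let $S$ be a closed connected surface of genus $g\geq 2$ with base point $*$. Set $\Phi=\pi_1(S,*)$ and $\mathcal M=\Mod(S,*)$. By the Birman exact sequence \cite{FM}, we identify $\Phi$ with the kernel of $\mathcal M\to\Mod(S)$, so that $\psi x\psi^{-1}=\psi(x)$ for $\psi\in\mathcal M$ and $x\in\Phi$.

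A \emph{curve} will be a simple closed curve in $S-\{*\}$, considered up to isotopy. A \emph{loop of} a curve $c$ is an element of $\Phi$ freely homotopic to $c$ with either orientation. The right Dehn twist $\tau_c\in\mathcal M$ changes elements of $\Phi$ by inserting loops of $c$. Therefore it preserves every homomorphism on $\Phi$ that kills $c$.

A \emph{positive word} $R$ is a finite sequence of right twists about non-separating curves whose product $\overline R\in\mathcal M$ lies in $\Phi$. These curves are the \emph{curves of} $R$. We call $R$ a \emph{relator} if $\overline R=1$. The image of $R$ in $\Mod(S)$ defines a Lefschetz fibration $X_R\to S^2$, see \cite{GS}.

For $R=(\tau_1,\dots,\tau_n)$, set
$$V(R)=\{\,x_1\tau_1x_1^{-1}\cdots x_n\tau_nx_n^{-1}\ \vert\ x_1,\dots,x_n\in\Phi\,\}\subset\Phi.$$
This set contains $\overline R$ and is invariant under conjugation in $\Phi$. For a concatenation, $V(RR')=V(R)V(R')$. Since $\Phi$ is normal in $\mathcal M$, the set $V(R)$ is preserved by the Hurwitz moves $(\tau,\tau')\leftrightarrow(\tau\tau'\tau^{-1},\tau)$.

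The following lemma is known, see \cite[Section 2]{BH} and \cite{HP}.

\begin{lemma}\label{sec}
{\rm (a)} If $1\in V(R)$, then $X_R$ has a smooth section.

{\rm (b)} If $X_R$ has a continuous section, then $\overline R$ lies in the normal closure of the curves of $R$.
\end{lemma}

\begin{proof}
Under the assumption of (a), the monodromy factorization of $X_R$ lifts to a factorization of $1\in\mathcal M$ into Dehn twists. The marked point then sweeps out a smooth section.

For (b), let $X^0$ be the part of $X_R$ over a disk containing all critical values. Then $\pi_1(X^0)$ is the quotient of $\Phi$ by the curves of $R$. Trivialize $X_R$ over the complementary disk, so that $\partial X^0=S\times S^1$. The marked point gives a section of $X^0$ whose boundary represents $(\overline R^{\,\pm 1},1)\in\Phi\times\ZZ$, up to conjugation. A section of $X_R$ gives a section of $X^0$ whose boundary is homotopic to $\{*\}\times S^1$. Both boundaries are null-homotopic in $X^0$. Hence $\overline R$ is trivial in $\pi_1(X^0)$.
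\end{proof}

For a relator $R$, let $\langle R\rangle\subset\mathcal M$ be the group generated by its twists. In the next lemma the element $\psi$ may be arbitrarily long, while the word $RR$ is fixed. The first step of the proof is standard, cf.\ \cite{Au}.

\begin{lemma}\label{absorb}
Let $c$ be a curve of a relator $R$ and let $\psi\in\langle R\rangle$. Then $V(RR)$ contains all loops of $\psi(c)$.
\end{lemma}

\begin{proof}
Hurwitz moves can carry a block $R'$ with product $1$ past any twist without changing either of them. They also transform $(\tau,R')$ into $(\tau R'\tau^{-1},\tau)$ and $(R',\tau)$ into $(\tau,\tau^{-1}R'\tau)$. So $RR$ is Hurwitz equivalent to $R\,(\psi R\psi^{-1})$. Since $1\in V(R)$, we get $V(RR)\supset V(\psi R\psi^{-1})$.

A cyclic permutation of a relator is also a composition of Hurwitz moves. Thus we may assume that the first twist of $\psi R\psi^{-1}$ is $\tau=\tau_{\psi(c)}$. Conjugating only this twist, we see that $V(RR)$ contains $x\tau x^{-1}\tau^{-1}=x\,\tau(x)^{-1}$ for all $x\in\Phi$. Take for $x$ a loop crossing $\psi(c)$ once, and then its inverse. This gives loops of $\psi(c)$ with both orientations. The claim follows by conjugation invariance.
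\end{proof}

\subsection{The main lemma}
Let $Q_8$ be the quaternion group. Set $\Lambda=G\times Q_8$, and let $\zeta\in\Lambda$ be the element $-1$ of $Q_8$. Extend the presentation of $G$ to a finite presentation of $\Lambda$. From now on, $F$ is the free group on the generators of $\Lambda$, and $f\mapsto\overline f$ is the projection $F\to\Lambda$.

Given a homomorphism $\varepsilon$ from the fundamental group of a surface to $\Lambda$, we call a curve or a connected subsurface \emph{null} if $\varepsilon$ kills its fundamental group. A positive word is \emph{null} if all its curves are.

\begin{lemma}\label{key}
For every sufficiently large $g$, there are an epimorphism $\varepsilon:\Phi\to\Lambda$, a null positive word $R_0$, a null relator $R$, curves $\nu,\alpha,\alpha'$, an element $z\in\Phi$, and a homomorphism $F\to\mathcal M$, $f\mapsto\beta_f$, with the following properties.

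{\rm (a)} We have $\varepsilon(\overline R_0)=\varepsilon(z)=\zeta$ and $z\in\ncl{\nu,\alpha,\alpha'}$.

{\rm (b)} The curves of $R$ include $\nu$ and $\alpha$, and they normally generate $\Ker\varepsilon$.

{\rm (c)} Each $\beta_f$ fixes $\nu$ and the conjugacy class of $z$. The curve $\beta_f(\alpha')$ meets $\nu$ once, and $\varepsilon$ sends one of its loops to $\overline f^{\,-1}\zeta$.

{\rm (d)} If $\overline f=1$, then $\beta_f(\alpha)=\psi(\alpha)$ for some $\psi\in\langle R\rangle$.
\end{lemma}

This lemma is proved in Section \ref{pfkey}.

\subsection{Proof of Theorem \ref{t2}}
Fix the data of Lemma \ref{key}. Given $w$, view $v=v(w)$ as an element of $F$ and set
$$c_w=\beta_v(\alpha'),\qquad \varphi_w=\tau_\nu\tau_{c_w},\qquad R_w=R\,(\varphi_wR\varphi_w^{-1}).$$
Since $c_w$ meets $\nu$ once, $\varphi_w(\nu)=c_w$. So $R_w$ is a relator whose curves include $c_w$ and all curves of $R$.

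By (a) and (b), $\overline R_0^{\,-1}$ is a product of $z$ and some number $N_1$ of loops of curves of $R$. By (a), $z$ is a product of some number $N_2$ of loops of $\nu,\alpha,\alpha'$. Applying $\beta_v$ and using (c), we see that $z$ is also a product of $N_2$ loops of $\nu,\beta_v(\alpha),c_w$. Thus, for $N=N_1+N_2$,
\begin{equation}\label{prod}
\text{$\overline R_0^{\,-1}$ is a product of $N$ loops of $\beta_v(\alpha)$ and of curves of $R_w$.}
\end{equation}
The number $N$ does not depend on $w$. Let $X_w$ be the Lefschetz fibration defined by the positive word $R_0(R_wR_w)^N$. It is computable from $w$, and its number of critical points does not depend on $w$.

Suppose that $w=1$. Then $\overline v=1$. By (d) and Lemma \ref{absorb}, all $N$ factors in \eqref{prod} lie in $V(R_wR_w)$. Hence
$$1=\overline R_0\,\overline R_0^{\,-1}\in V(R_0(R_wR_w)^N),$$
and $X_w$ has a smooth section by Lemma \ref{sec}(a).

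Suppose that $w\neq 1$. Let $j:G\to G'$ be as in Lemma \ref{central}. Let $\Lambda'$ be the quotient of $G'\times Q_8$ by the central involution $(j(v),-1)$. The image of $\zeta$ in $\Lambda'$ is non-trivial. Let $\varepsilon':\Phi\to\Lambda'$ be the composition of $\varepsilon$ with the natural map $\Lambda\to\Lambda'$. It kills the curves of $R_0$ and $R$, and by (c) it kills $c_w$. So it is preserved by $\varphi_w$ and kills all curves of $R_w$. However, it does not kill the product $\overline R_0$ of our positive word. By Lemma \ref{sec}(b), $X_w$ has no continuous section.

Thus an algorithm for either kind of section would solve the word problem in $G_0$. \qed

\section{Proof of Lemma \ref{key}}\label{pfkey}

\subsection{Involutions}
Factorizations of involutions into right twists are well known, see for instance \cite{Ko}. We need the following pointed form.

\begin{lemma}\label{inv}
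Let $\iota$ be an involution of $S$ with at least four fixed points. Let $I\subset S/\iota$ be an embedded arc joining two branch points and missing the others. Then some element of order two in $\mathcal M$ lying over $\iota$ is a product of right twists about non-separating curves whose projections to $S/\iota$ are null-homotopic. One of these curves is isotopic in $S$ to the preimage of $I$.
\end{lemma}

\begin{proof}
The triple $(S,\iota,I)$ is determined up to diffeomorphism by the genus and the number of fixed points. Indeed, this is clear for the quotient surface with its branch points and the arc. Two double coverings with these branch points differ by a class in $H^1(S/\iota;\ZZ/2)$. Dragging a third branch point around a loop disjoint from $I$ changes the covering by the dual of this loop, and all classes arise in this way. So it suffices to treat one model.

Let $2k\geq 4$ be the number of fixed points. By the Riemann existence theorem, there is a Riemann surface $\Sigma$ of the same genus as $S/\iota$ with a meromorphic function $f$ of degree $2k$ whose poles are simple and whose critical points are non-degenerate, with distinct critical values. Let $L$ be a line bundle whose square has a section $s_0$ vanishing exactly at the poles of $f$, to first order. Set $s_1=fs_0$ and
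$$X=\{(x,y,t)\ \vert\ x\in\Sigma,\ y\in L_x,\ t\in\CC,\ y^2=ts_0(x)-s_1(x)\}.$$
The projection $t:X\to\CC$ is a Lefschetz fibration. Its fiber over $t$ is a double covering of $\Sigma$ branched at $f^{-1}(t)$. Each vanishing cycle is the preimage of an arc joining two branch points, and it is non-separating because there are other branch points. It is null-homotopic in $X$, and so its projection to $\Sigma$ is null-homotopic.

Pick a pole $x_0$ of $f$ and $y_0$ with $y_0^2=-s_1(x_0)$. Then $t\mapsto(x_0,y_0,t)$ is a section. The monodromy of the pointed fiber around a large circle is therefore a product of right twists about the vanishing cycles.

To compute this monodromy, substitute $t=u^{-2}$ and $y=y'/u$. We get the family $y'^2=s_0-u^2s_1$, which is smooth for all small $u$ including $0$, and its section $(x_0,uy_0,u)$. The involution $(x,y',u)\mapsto(x,-y',-u)$ preserves this section, and for $u\neq 0$ the quotient is the original pointed family. So the monodromy is the restriction of this involution to the fiber $y'^2=s_0$. This restriction is the covering involution, and the marked point is one of its $2k$ fixed points.
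\end{proof}

\subsection{The homomorphism $\varepsilon$ and the word $R_0$}\label{klein}
In $\widehat\Lambda=\Lambda\times(\ZZ/2)^2$, consider the central involutions
$$\zeta_1=(1,(1,0)),\qquad \zeta_2=(1,(0,1)),\qquad \zeta_3=(\zeta,(1,1)).$$
Their product is $\zeta$. Write $g=4k-3+l$ with $l\in\{8,9,10,11\}$. In these four cases, let $(l_1,l_2,l_3)$ be $(4,2,2)$, $(3,3,3)$, $(4,4,2)$, $(5,3,3)$, respectively. We assume $g$ so large that $k\geq 3\operatorname{rank}F+4$.

Let $O$ be the orbifold of genus $k$ with $l$ cone points of order two. Its group is
$$\Delta=\langle a_1,b_1,\dots,a_k,b_k,e_1,\dots,e_l\ \vert\ e_i^2=1,\ [a_1,b_1]\cdots[a_k,b_k]\,e_1\cdots e_l=1\rangle.$$
Define $\widehat\varepsilon:\Delta\to\widehat\Lambda$ as follows.
\begin{itemize}
\item For $j=1,2,3$, send $l_j$ of the generators $e_i$ to $\zeta_j$. The product of all these images is $\zeta^l$.
\item Send $a_1,b_1$ to elements of $Q_8$ with commutator $\zeta^l$, and send the other $b_i$ to $1$.
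\item Send $a_2,\dots,a_k$ to three copies of the list of generators of $\Lambda$, followed by at least three units.
\end{itemize}
The subgroup $\widehat\varepsilon^{\,-1}(\Lambda)$ is torsion-free and has index $4$. By the Riemann--Hurwitz formula it is a surface group of genus $g$. We identify it with $\Phi$, and we let $\varepsilon:\Phi\to\Lambda$ be the restriction of $\widehat\varepsilon$. It is an epimorphism.

The covering group of $S\to O$ consists of the identity and three involutions $\iota_1,\iota_2,\iota_3$, corresponding to $\zeta_1,\zeta_2,\zeta_3$. The involution $\iota_j$ has $2l_j\geq 4$ fixed points. The action of $\Delta$ on $\Phi$ by conjugation identifies $\Delta$ with the preimage of the covering group in $\mathcal M$. An element of order two lying over $\iota_j$ is conjugate to one of the $e_i$, so $\widehat\varepsilon$ sends it to $\zeta_j$. The kernel of $\Phi\to\pi_1(S/\iota_j)$ lies in the subgroup generated by such elements. Since $\langle\zeta_j\rangle\cap\Lambda=1$, this kernel is contained in $\Ker\varepsilon$.

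Lemma \ref{inv} now gives sequences $A_1,A_2,A_3$ of right twists about non-separating null curves. The product of $A_j$ has order two, lies over $\iota_j$, and maps to $\zeta_j$. Set
$$R_0=A_1A_2A_3.$$
This is a null positive word with $\varepsilon(\overline R_0)=\zeta$. Also, $A_1A_1$ is a null relator.

Let $O'\subset O$ be a disk containing the cone points, whose complement carries the generators $a_i,b_i$. This complement lifts homeomorphically to $S$. The lift contains six disjoint subsurfaces. Three of them have fundamental groups mapping onto $\Lambda$. The other three are \emph{null handles}, that is, null one-holed tori.

The preimage of $O'$ in $S/\iota_1$ is connected and contains all $2l_1\geq 6$ branch points of $S\to S/\iota_1$. Choose in it a disk containing exactly five of them. The preimage $V_0\subset S$ of this disk is a null subsurface of genus two with connected boundary, disjoint from the six subsurfaces. In constructing $A_1$, we take the arc $I$ in this disk. Then one curve of $A_1$ is isotopic in $S$ to a non-separating curve in $V_0$.

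We may assume that $*$ lies outside all these subsurfaces. Let $Y$ be obtained from $S$ by removing $\Int V_0$ and a small open disk having $*$ on its boundary.

\subsection{Null curves}
A \emph{handle curve} is a non-separating curve in a null handle.

\begin{lemma}\label{gen}
Let $\Sigma$ be a connected surface with a homomorphism $\pi_1(\Sigma)\to\Lambda$. If $\Sigma$ contains a null handle, then the kernel is normally generated by handle curves.
\end{lemma}

\begin{proof}
Use Section \ref{simple}, with $c$ and $t$ given by two curves of the null handle that meet once. Modulo $\ncl{m,t}$, any element $x$ of the kernel equals some $u\in P$, and $u$ lies in the kernel. The simple curve $tu'$ of Lemma \ref{push} is null and meets $c$ once. A neighborhood of its union with $c$ is a null handle. Finally, $x\in\ncl{m,t,tu'}$.
\end{proof}

Let $\mathcal C$ be the set of all curves of all null relators. Let $\mathcal N\subset\mathcal M$ be the group generated by the twists about all null curves in $Y$.

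\begin{lemma}\label{pos}
The set $\mathcal C$ contains all handle curves in $Y$ and normally generates $\Ker\varepsilon$. The twists about the curves of $\mathcal C$ generate a group containing $\mathcal N$.
\end{lemma}

\begin{proof}
Let $U\subset S-\{*\}$ be any null subsurface containing $V_0$. Since its genus is at least two, $\Mod(U)$ is generated by twists about non-separating curves, and it acts transitively on these curves \cite{FM}. It preserves $\varepsilon$, and so it conjugates null relators to null relators.

Two curves that are isotopic in $S$ differ by an element of $\Phi\subset\mathcal M$. Hence some non-separating curve of $V_0$ is a curve of a $\Phi$-conjugate of $A_1A_1$. It follows that all non-separating curves of $U$ lie in $\mathcal C$, and that their twists generate the image of $\Mod(U)$ in $\mathcal M$.

Apply this to $V_0$ itself, to $V_0$ joined by a band to a null handle in $Y$, and to $V_0$ joined by a band to an annular neighborhood of a null curve in $Y$. This gives the first and last claims, and shows that $\pi_1(V_0)\subset\ncl{\mathcal C}$. The group $\Phi/\ncl{\pi_1(V_0)}$ is a quotient of $\pi_1(Y)$. So the remaining claim follows from Lemma \ref{gen} applied to $Y$.
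\end{proof}

\subsection{Braids}
Join two of our three null handles by a band that avoids the other four subsurfaces. We get a null subsurface $U_0\subset Y$ of genus two. View it as a disk $D$ with four holes $D_1,\dots,D_4$ and two tubes, joining $D_1$ to $D_2$ and $D_3$ to $D_4$. Let $\nu$ be the core circle of the first tube. Let $\alpha$ be a curve running once through this tube and closing up along an arc in $D$. Both are handle curves.

Let $Y'$ be $Y$ with the two tubes removed, and let $\overline Y$ be $Y'$ with the four holes capped. The restriction of $\varepsilon$ to $\pi_1(Y',*)$ factors through $\pi_1(\overline Y)$. Let $\mathcal P$ be the kernel of $\Mod(Y')\to\Mod(\overline Y)$. It is the framed pure braid group of the four disks in $\overline Y$. Its elements preserve $\varepsilon$ on $\pi_1(Y')$. They extend by the identity to elements of $\mathcal M$, which we denote by the same letters.

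Choose paths $p_i$ in $Y'$ from $*$ to $\partial D_i$ which coincide until they reach $D$ and then stay in $D$. For $\beta\in\mathcal P$, set
$$\lambda_i(\beta)=\varepsilon(p_i\,\beta(p_i)^{-1}).$$
This defines a homomorphism $\lambda=(\lambda_1,\dots,\lambda_4):\mathcal P\to\Lambda^4$. It is the composition of the natural epimorphisms $\mathcal P\to\pi_1(\overline Y)^4\to\Lambda^4$.

Represent $\alpha$ by the based loop that follows $p_1$, the first tube, and $p_2^{-1}$. Then
\begin{equation}\label{alpha}
\beta(\alpha)=(\beta(p_1)p_1^{-1})\,\alpha\,(p_2\beta(p_2)^{-1}),\qquad \varepsilon(\beta(\alpha))=\lambda_1(\beta)^{-1}\lambda_2(\beta).
\end{equation}
Similar formulas hold for the second tube. Hence $\beta$ preserves $\varepsilon$ on all of $\Phi$ whenever $\lambda_1(\beta)=\lambda_2(\beta)$ and $\lambda_3(\beta)=\lambda_4(\beta)$.

\begin{lemma}\label{braid}
If $\beta\in\mathcal P$ and $\lambda(\beta)=(x,x,x^{-1},x^{-1})$ for some $x\in\Lambda$, then $\beta\in\mathcal N$.
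\end{lemma}

\begin{proof}
Suppose first that $x=1$. The twists about null curves in $Y'$ generate a subgroup of $\Mod(Y')$ normalized by $\mathcal P$. It suffices to show that this subgroup contains a set of normal generators of $\Ker\lambda$ in $\mathcal P$.

The kernel of $\mathcal P\to\pi_1(\overline Y)^4$ is normally generated by twists about curves surrounding one or two holes. The former change the framings, and the latter are meridians of the diagonals in $\overline Y^4$; cf.\ \cite{Go}. All these curves are null.

The surface $\overline Y$ contains our third null handle. By Lemma \ref{gen}, the kernel of $\pi_1(\overline Y)^4\to\Lambda^4$ is normally generated by null simple loops in the separate factors. Such a loop lifts to the braid that drags one disk along it. This braid is a product of twists and inverse twists about the two null curves on either side of the loop and about the boundary of the disk. This settles the case $x=1$.

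For general $x$, choose $\beta_0\in\mathcal P$ with $\lambda(\beta_0)=(x,x,1,1)$. It preserves $\varepsilon$ and $Y$, so it normalizes $\mathcal N$. Let $\vartheta$ be a diffeomorphism supported in $U_0$ that exchanges the two tubes, sending $D_1,D_2$ to $D_3,D_4$ and conversely. Since $U_0$ is null and $\Mod(U_0)$ is generated by twists, $\vartheta\in\mathcal N$. Hence $[\beta_0,\vartheta]\in\mathcal N$. On the other hand, $\vartheta\beta_0\vartheta^{-1}$ lies in $\mathcal P$ and has $\lambda$-value $(1,1,x,x)$. So $[\beta_0,\vartheta]$ lies in $\mathcal P$ and has the same $\lambda$-value as $\beta$. The claim now follows from the case $x=1$.
\end{proof}

\subsection{End of the proof}
Recall the three subsurfaces from Section \ref{klein} whose groups map onto $\Lambda$. Extend them by bands to disjoint subsurfaces $Y_1,Y_2,Y_3\subset\overline Y$ containing $D_1$, $D_2$, and $D_3\cup D_4$, respectively. We choose $Y_3$ disjoint from the arc $\alpha\cap D$.

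For each free generator $x$ of $F$, choose braids in $Y_1$, $Y_2$, $Y_3$ with $\lambda$-values $(\overline x,1,1,1)$, $(1,\overline x,1,1)$, $(1,1,\overline x,\overline x)$, respectively. Braids in different $Y_i$ commute. We obtain a homomorphism $\beta:F\times F\times F\to\mathcal P$ with
$$\lambda(\beta(f_1,f_2,f_3))=(\overline f_1,\overline f_2,\overline f_3,\overline f_3).$$
The third factor fixes the curve $\alpha$. Choose $f_0\in F$ with $\overline f_0=\zeta$, and set
$$\beta_f=\beta(f,1,1),\qquad \alpha'=\beta(1,f_0,1)(\alpha).$$

After capping $D_2$, the braid $\beta(1,f_0,1)$ is isotopic to the identity by an isotopy that drags $D_2$ along a loop in $Y_2$. By \eqref{alpha}, we have $\alpha'\equiv\alpha z$ modulo $\ncl{\nu}$, where $z\in\Phi$ is conjugate to a loop in $Y_2-D_2$. Thus $z\in\ncl{\nu,\alpha,\alpha'}$ and $\varepsilon(z)=\zeta$. Together with Section \ref{klein}, this proves (a).

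Since $Y_2$ is disjoint from $Y_1$, each $\beta_f$ fixes the conjugacy class of $z$. All elements of $\mathcal P$ fix $\nu$, so $\beta_f(\alpha')$ meets $\nu$ once. By \eqref{alpha}, its image under $\varepsilon$ is $\overline f^{\,-1}\zeta$. This proves (c).

By Lemma \ref{braid}, the group $\mathcal N$ contains the finitely many elements
\begin{equation}\label{gens}
\beta(x,x,x^{-1}),\qquad \beta(r,1,1),
\end{equation}
where $x$ runs over the generators of $\Lambda$ and $r$ over its relators. Since $\Lambda$ is finitely presented, $\Ker\varepsilon$ is the normal closure of a finite set. By Lemma \ref{pos}, we can therefore concatenate finitely many null relators to obtain a null relator $R$ such that (b) holds and $\langle R\rangle$ contains all elements \eqref{gens}.

Finally, let $\overline f=1$. By Section \ref{mih}, the pair $(f,1)$ is a word in the pairs $(x,x)$ and $(r,1)$. The same word in the elements \eqref{gens} gives $\psi=\beta(f,1,f')\in\langle R\rangle$ for some $f'\in F$. Since the third factor fixes $\alpha$, we have $\psi(\alpha)=\beta_f(\alpha)$. This proves (d) and completes the proof of Lemma \ref{key}. \qed

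\end{document}
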